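\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newcommand{\defi}[1]{{\upshape\sffamily #1}}
\newcommand{\bw}{\bigwedge\nolimits}
\newcommand{\oo}{\otimes}
\newcommand{\lra}{\longrightarrow}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\mc}[1]{\mathcal{#1}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Rees}{Rees}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\coker}{coker}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\begin{document}

\title[Relations between the quadrics defining a smooth variety]
{Relations between the quadrics defining a smooth projective variety}
\author{Claude}
\date{Autonomous unpublished manuscript}

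\begin{abstract}
Let $I$ be the ideal of an arbitrary smooth complex projective variety, embedded by a sufficiently ample line bundle. We prove that the Rees algebra of $I$ is defined by the linear syzygies of $I$ and the quadratic relations between its generators. In particular, $I$ is of fiber type. We also show that the Rees algebra and the special fiber ring have rational singularities, that all powers of $I$ simultaneously have linear resolutions for any prescribed number of steps, and we bound the degrees of the higher syzygies of the special fiber ring. The proof combines a vanishing theorem on symmetric products, an identity for functions of three points, and the Kempf--Weyman technique.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Let $X$ be a smooth connected complex projective variety of dimension $m\geq 1$, embedded in $\PP V$ by a very ample line bundle $L$, where $V=H^0(X,L)$. The space $W\subset\Sym^2V$ of quadrics containing $X$ defines a rational map
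\begin{equation}\label{eq:Phi}
\Phi:\PP V\dashrightarrow\PP W .
\end{equation}
We are interested in the equations of the image of $\Phi$, which are the algebraic relations between the quadrics, and in the equations of its graph.

These equations are known for a few special varieties. When $X$ is a Segre product of two projective spaces, $W$ is spanned by the $2\times 2$ minors of a generic matrix. Huang, Perlman, Polini, Raicu and Sammartano \cite{HPPRS} proved that the relations are then generated by quadrics and cubics, as predicted by Bruns, Conca and Varbaro \cite{BCV}. They asked whether these relations, together with the syzygies of the minors, define the graph. For rational normal scrolls, the image and the graph are both defined by quadrics, by work of Conca, Herzog and Valla \cite{CHV} and of Sammartano \cite{Sam}. All these results depend on a large group of symmetries or on an explicit toric or monomial degeneration. In this paper we solve the problem for every $X$, provided that $L$ is sufficiently ample.

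To state the results, let $S=\Sym(V)$, let $I\subset S$ be the homogeneous ideal of $X$, and let $\mc{I}$ be its ideal sheaf. We say that a statement holds \defi{for $L\gg0$} if there is a line bundle $L_0$ on $X$ such that it holds whenever $L\oo L_0^{-1}$ is nef. By theorems of Mumford and Green \cite{Mum,Gre}, for $L\gg0$ the ideal $I$ is generated by $W$ and its syzygies are linear. We put $R=\Sym(W)$. The coordinate rings of the graph and of the image of $\Phi$ are then the \defi{Rees algebra} and the \defi{special fiber ring}
\[
\Rees(I)=\bigoplus_{d\geq0}I^d=(S\oo R)/\mc{J},
\qquad
A=\bigoplus_{d\geq0}(I^d)_{2d}.
\]
The ideal $I$ is of \defi{fiber type} if $\mc{J}$ is generated by the syzygies of $I$ and the equations of~$A$.

\begin{theorem}\label{thm:main}
For $L\gg0$, the ideal $\mc{J}$ is generated by the two spaces of quadrics
\[
\ker\left(V\oo W\lra\Sym^3V\right)
\quad\text{and}\quad
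\ker\left(\Sym^2W\lra\Sym^4V\right).
\]
In particular, $I$ is of fiber type, and the relations between the quadrics containing $X$ are generated in degree two.
\end{theorem}

Some positivity is necessary: the Segre variety of $3\times4$ matrices has minimal cubic relations \cite{BCV}. Sidman and Smith \cite{SS} showed that for $L\gg0$ the ideal $I$ is generated by the $2\times2$ minors of a matrix of linear forms. By Theorem~\ref{thm:main}, linear and quadratic relations suffice for those minors.

The proof also describes the powers of $I$. We write $I^{(d)}=\bigoplus_nH^0(\PP V,\mc{I}^d(n))$. Since $X$ is smooth, this is the $d$-th symbolic power of $I$.

\begin{theorem}\label{thm:powers}
Fix $p\geq1$. For $L\gg0$ the following hold for all $d\geq1$ simultaneously.
\begin{enumerate}
\item We have $(I^d)_n=(I^{(d)})_n$ for $n\geq2d$, and $H^j(\PP V,\mc{I}^d(n))=0$ for $j\geq1$ and $n\geq2d-1$.
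\item We have $\Tor_l^S(I^d,\CC)_n=0$ for $l\leq p$ and $n\neq2d+l$.
\end{enumerate}
Moreover, $\Rees(I)$ and $A$ have rational singularities, so they are normal and Cohen--Macaulay.
\end{theorem}

The last assertion holds even when $S/I$ is not Cohen--Macaulay for any $L$, as happens for abelian surfaces. The case $d=1$ of (2) is Green's theorem. Vanishing theorems for $\mc{I}^d$ go back to Bertram, Ein and Lazarsfeld \cite{BEL}, whose bound on $n$ involves the codimension of $X$. Sharper results for curves, or for $d=2$, are found in \cite{Tha,Wah,Ver}.

Finally, we bound the higher syzygies of $A$ by a function that does not depend on~$X$. Here $W$ is placed in degree one.

\begin{theorem}\label{thm:higher}
Fix $p\geq1$. For $L\gg0$ and $1\leq i\leq p$ we have
\[
\Tor_i^R(A,\CC)_d=0\quad\text{for }d>\tfrac{3i}{2}+1 .
\]
\end{theorem}

Our bounds on $L$ are not effective. In particular, the theorems do not apply to a given small embedding, such as the one in \cite{HPPRS}. The main difficulty is that one line bundle $L$ has to work for all powers $I^d$, while asymptotic vanishing theorems control only finitely many sheaves at a time. The argument has four steps.

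\medskip

\noindent{\bf Step 1.} Every sheaf built from $V$ and $L$ by tensor products, kernels and cokernels loses its higher cohomology after a single twist by $L\gg0$. The idea of expressing such sheaves through fixed sheaves on products of $X$ is due to Green \cite{Gre}; see also \cite{Ina,SS}. We apply it to the bundle $\xi$ whose fiber at $x$ consists of the quadrics in $W$ that are singular at $x$.

\medskip

\noindent{\bf Step 2.} We show that products of two linear syzygies span $H^0(X,\xi\oo\xi\oo L^2)$. This reduces to an identity for functions on $X^3$. It is this step that rules out cubic relations.

\medskip

\noindent{\bf Step 3.} We identify the $i$-th Koszul homology of $W$ on $S$, in degrees at least $3i+2$, with the sections of twists of $\bw^i\xi$.

\medskip

\noindent{\bf Step 4.} We filter the Koszul complex by the powers of $I$, and resolve the layers with the Kempf--Weyman technique. This step is modelled on \cite[Section~4]{HPPRS}, where the layers are identified through their decompositions into irreducible representations. In our setting the identification comes from Step 3. Only a bounded number of exterior powers of $\xi$ are involved, which gives the uniformity in $d$.

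\medskip

\noindent{\bf Organization.} Section~\ref{sec:prelim} contains Step 1. Sections~\ref{sec:products}, \ref{sec:koszul} and~\ref{sec:filtration} carry out Steps 2, 3 and 4. We prove Theorems~\ref{thm:main} and~\ref{thm:higher} in Section~\ref{sec:proof}, and Theorem~\ref{thm:powers} in Section~\ref{sec:powers}.

\section{Preliminaries}\label{sec:prelim}

In this section we set up the vanishing results used throughout the paper. Any finite collection of statements that hold for $L\gg0$ holds simultaneously for $L\gg0$. We always take $L$ very ample.

\subsection{Natural sheaves}\label{subsec:natural}

Let $X^{(n)}=X^n/\mathfrak{S}_n$, and let $L^{(n)}$ be the line bundle on $X^{(n)}$ obtained by descending $L^{\boxtimes n}$. To a coherent sheaf $\mc{F}$ on $X\times X^{(n)}$, chosen independently of $L$, we associate the sheaf
\[
\mc{F}_L=\pi_{1*}\left(\mc{F}\oo\pi_2^*L^{(n)}\right)
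\]
on $X$, where $\pi_1,\pi_2$ are the projections. We call $\mc{F}_L$ a \defi{natural sheaf} of weight $n$, with \defi{model} $\mc{F}$. Similarly, a coherent sheaf $\mc{G}$ on $X^{(n)}$ is the model of a \defi{natural vector space} $\mc{G}_L=H^0(X^{(n)},\mc{G}\oo L^{(n)})$, and then $\mc{G}_L\oo\mc{O}_X$ is a natural sheaf. A \defi{natural map} is one induced by a map of models.

For example, $V$ is natural with model $\mc{O}_X$, and $L$ is natural with model the structure sheaf of the diagonal in $X\times X$. The evaluation map $V\oo\mc{O}_X\to L$ is natural. For fixed $r\geq1$, the space $H^0(X,\mc{F}_L\oo L^r)$ is natural of weight $n+r$. Its model is the direct image of $\mc{F}$ under the finite map $(x,D)\mapsto rx+D$.

Given models $\mc{F},\mc{F}'$ of weights $n,n'$, we pull them back to $X\times X^{(n)}\times X^{(n')}$, tensor them, and push forward along the addition map to $X\times X^{(n+n')}$. We denote the result by $\mc{F}*\mc{F}'$.

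\begin{lemma}\label{lem:natural}
For fixed models, the following hold for $L\gg0$.
\begin{enumerate}
\item $H^j(X,\mc{F}_L\oo L^r)=0$ for all $j\geq1$ and all $r\geq1$.
\item A given short exact sequence of models induces a short exact sequence of natural sheaves, or of natural vector spaces.
\item The canonical map $\mc{F}_L\oo\mc{F}'_L\to(\mc{F}*\mc{F}')_L$ is an isomorphism.
\end{enumerate}
\end{lemma}

\begin{proof}
Fujita's theorem \cite[Theorem~1.4.35]{Laz} states that for a coherent sheaf $\mc{F}$ and an ample line bundle $H$ on a projective scheme, there is an $a_0$ such that $\mc{F}\oo H^a\oo N$ has no higher cohomology for all $a\geq a_0$ and all nef $N$. Ampleness and nefness on $X\times X^{(n)}$ can be checked on the finite cover $X^{n+1}$. Hence for $L\gg0$ we have
\[
H^j\left(X\times X^{(n)},\,\mc{F}\oo(L^r\boxtimes L^{(n)})\right)=0
\quad\text{for all }j,r\geq1 .
\]
Taking $r$ large gives $R^j\pi_{1*}(\mc{F}\oo\pi_2^*L^{(n)})=0$ for $j\geq1$. This proves (2) for sheaves, and (1) follows from the Leray spectral sequence. For vector spaces, apply Fujita's theorem on $X^{(n)}$.

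If $\mc{F}$ and $\mc{F}'$ are direct sums of external tensor products of line bundles, then (3) is the K\"unneth formula. In general, choose presentations of $\mc{F}$ and $\mc{F}'$ by such sheaves, and use (2) together with the right exactness of $\oo$ and $*$.
\end{proof}

Thus kernels, images and cokernels of natural maps are natural for $L\gg0$, and so are tensor products. Permutations of tensor factors are natural maps, so the same holds for symmetric and exterior powers. Applying part (1) to a kernel gives the following statement, which we use repeatedly.

\begin{lemma}\label{lem:onto}
Let $\mc{E}\to\mc{E}'$ be a natural map of natural sheaves, with image $\mc{E}''$. For $L\gg0$, the map $H^0(X,\mc{E}\oo L^r)\to H^0(X,\mc{E}''\oo L^r)$ is surjective for all $r\geq1$.\qed
\end{lemma}

\subsection{Syzygies of modules of sections}\label{subsec:syzygies}

Let $\mc{M}=\ker(V\oo\mc{O}_X\to L)$, which is a natural vector bundle. For a graded $S$-module $M$, the space $\Tor_l^S(M,\CC)_{n+l}$ is the middle homology of
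\begin{equation}\label{eq:three-term}
\bw^{l+1}V\oo M_{n-1}\lra\bw^lV\oo M_n\lra\bw^{l-1}V\oo M_{n+1}.
\end{equation}

\begin{lemma}\label{lem:kernel-bundle}
Let $\mc{E}$ be a vector bundle on $X$, and let $M=\bigoplus_nH^0(X,\mc{E}\oo L^n)$. If $H^1(X,\bw^{l+1}\mc{M}\oo\mc{E}\oo L^{n-1})=0$, then \eqref{eq:three-term} is exact.
\end{lemma}

\begin{proof}
The kernel of the second map is $H^0(X,\bw^l\mc{M}\oo\mc{E}\oo L^n)$. Now tensor the sequence
$0\to\bw^{l+1}\mc{M}\to\bw^{l+1}V\oo\mc{O}_X\to\bw^l\mc{M}\oo L\to0$
with $\mc{E}\oo L^{n-1}$ and take cohomology.
\end{proof}

Let $B=\bigoplus_{n\geq0}H^0(X,L^n)$. Lemmas~\ref{lem:natural} and~\ref{lem:kernel-bundle} recover Green's theorem: for fixed $l$ and $L\gg0$,
\begin{equation}\label{eq:green}
\Tor_l^S(B,\CC)_n=0\quad\text{for }n>l+1 .
\end{equation}
From now on we assume \eqref{eq:green} for $l\leq2$. Then $B=S/I$, the ideal $I$ is generated by $W$, and its syzygies are generated by
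\[
Z=\ker\left(V\oo W\lra\Sym^3V\right).
\]
Both $W=\ker(\Sym^2V\to H^0(X,L^2))$ and $Z$ are natural vector spaces.

\subsection{The bundles $\xi$ and $\eta$}\label{subsec:xi}

Let $\eta=(\mc{I}/\mc{I}^2)\oo L^2$, and define the vector bundle $\xi$ by
\begin{equation}\label{eq:xi}
0\lra\xi\lra W\oo\mc{O}_X\lra\eta\lra0 .
\end{equation}
Differentiation embeds $\eta$ in $V\oo L$. So $\xi$ is the kernel of the composition
\begin{equation}\label{eq:xi-natural}
W\oo\mc{O}_X\subset V\oo V\oo\mc{O}_X\lra V\oo L,
\end{equation}
and it is therefore a natural sheaf of weight two. Since $X$ is smooth,
\begin{equation}\label{eq:conormal}
(\mc{I}^u/\mc{I}^{u+1})(n)=\Sym^u\eta\oo L^{n-2u}.
\end{equation}
The next lemma treats infinitely many natural sheaves at once.

\begin{lemma}\label{lem:uniform}
Let $\mc{E}$ be a natural vector bundle. For $L\gg0$ we have
\[
H^j(X,\mc{E}\oo\Sym^u\eta\oo L^r)=0
\quad\text{for all }j\geq1,\ r\geq1,\ u\geq0 .
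\]
\end{lemma}

\begin{proof}
By \eqref{eq:xi}, $\Sym^u\eta$ has a left resolution with $k$-th term $\bw^k\xi\oo\Sym^{u-k}W$. It is therefore enough that $H^{j+k}(X,\mc{E}\oo\bw^k\xi\oo L^r)=0$ for all $k\geq0$. This is automatic for $k\geq m$. Lemma~\ref{lem:natural} covers the finitely many remaining $k$.
\end{proof}

\section{Products of linear syzygies}\label{sec:products}

A linear syzygy defines a section of $W\oo L$ that maps to zero in $\eta\oo L$, so $Z\subset H^0(X,\xi\oo L)$. This inclusion is strict in general, because the differential of a cubic that is singular along $X$ is also a section of $\xi\oo L$. In this section we show that the discrepancy disappears after taking products.

\begin{proposition}\label{prop:products}
For $L\gg0$, the multiplication map $Z\oo Z\to H^0(X,\xi\oo\xi\oo L^2)$ is surjective.
\end{proposition}

This is a natural map of vector spaces of weight six. By Lemma~\ref{lem:natural}(2), it suffices to prove that the map of models is surjective. The sets $U^{(6)}$, with $U\subset X$ affine open, cover $X^{(6)}$. We fix such a $U$, with coordinate ring $O$, and describe the sections of the models over it.

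We view $O^{\oo3}$ as the ring of functions of $(x_0,x_1,x_2)\in U^3$. It is an $O$-module through $x_0$. Let $\Lambda\subset O^{\oo3}$ be the ring of symmetric functions, and let $\sigma$ be the cyclic permutation of the three variables. By \eqref{eq:xi-natural}, the sections of the model of $\xi$ over $U\times U^{(2)}$ are
\[
\Xi=\left\{s\in O^{\oo3}:
\begin{array}{l}
s\text{ is symmetric in }x_1,x_2,\\
s=0\text{ whenever two of }x_0,x_1,x_2\text{ coincide}
\end{array}\right\}.
\]
The sections of the model of $Z$ over $U^{(3)}$ are the functions $s$ that are symmetric in $x_1,x_2$, vanish for $x_1=x_2$, and satisfy $s+\sigma s+\sigma^2s=0$. Setting $x_0=x_1$ in the last equation shows that such an $s$ lies in $\Xi$. So these sections form the $\Lambda$-module
\[
\Xi_0=\{s\in\Xi:s+\sigma s+\sigma^2s=0\}.
\]
We have to prove that the $(\Lambda\oo\Lambda)$-linear map
\begin{equation}\label{eq:mu}
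\mu:\Xi_0\oo_{\CC}\Xi_0\lra\Xi\oo_O\Xi
\end{equation}
is surjective.

For $a,b\in O$ we write $a_k=a(x_k)$ and
\[
\delta a=a_1-a_2,\qquad
[a,b]=a_0(b_1-b_2)+a_1(b_2-b_0)+a_2(b_0-b_1).
\]
Thus $[a,b]$ is the determinant of the vectors $(a_1-a_0,a_2-a_0)$ and $(b_1-b_0,b_2-b_0)$. It is alternating in $a,b$ and in $x_0,x_1,x_2$. Cramer's rule for three vectors in a plane gives
\begin{equation}\label{eq:cramer}
[a,b]\,\delta c+[b,c]\,\delta a+[c,a]\,\delta b=0 .
\end{equation}

\begin{lemma}\label{lem:generators}
The $\Lambda$-module $\Xi$ is generated by the functions $f_0\,[a,b]\,\delta c$ with $a,b,c,f\in O$.
\end{lemma}

\begin{proof}
We first show that the functions $[a,b]$ generate the ideal of the union $\Delta$ of the three diagonals of $U^3$. This is a local statement. Given a point of $U^3$, choose a map $U\to\mathbb{A}^m$ that is \'etale at its three coordinates and separates those that are distinct. Near the given point, $\Delta$ is the preimage of the corresponding union in $(\mathbb{A}^m)^3$ under an \'etale map. So we may assume $U=\mathbb{A}^m$.

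Use the coordinates $x_0$, $y=x_1-x_0$ and $z=x_2-x_0$, in which $x_0$ plays no role. For linear $a,b$, the functions $[a,b]$ span the $2\times2$ minors of the matrix with rows $y,z$. The quotient of $\CC[y,z]$ by these minors is the Segre ring $\bigoplus_k\Sym^k\CC^m\oo\CC[\alpha,\beta]_k$. In it, the ideal of $\{y=0\}\cup\{z=0\}\cup\{y=z\}$ is generated by $\Sym^3\CC^m\oo\alpha\beta(\alpha-\beta)$. This space is spanned by the Vandermonde determinants $[a,a^2]$ with $a$ linear, which proves the claim.

Hence every $s\in\Xi$ is a sum of terms $[a,b]\,g$. After averaging, we may take each $g$ antisymmetric in $x_1,x_2$. The identity
\[
2(b_1c_2-b_2c_1)=(c_1+c_2)\,\delta b-(b_1+b_2)\,\delta c
\]
shows that $g$ is a combination of functions $\delta c$ with coefficients symmetric in $x_1,x_2$. The ring of such coefficients is generated by the functions $f_0$ and $f_1+f_2=(f_0+f_1+f_2)-f_0$. It is therefore spanned over $\Lambda$ by the functions $f_0$.
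\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:products}]
Fix $a',b'\in O$, and let $T(a,b,f,c,c')$ be the class in $\coker(\mu)$ of
\[
f_0\,[a,b]\,\delta c\ \oo\ [a',b']\,\delta c'
\;=\;
[a,b]\,\delta c\ \oo\ f_0\,[a',b']\,\delta c' .
\]
By Lemma~\ref{lem:generators}, it is enough to show that $T=0$.

The cyclic sum of $\delta c$ is zero, and the cyclic sum of $f_0\,\delta c$ is $[f,c]$. Consequently
\[
[a,b]\,\delta c\in\Xi_0
\qquad\text{and}\qquad
f_0\,[a,b]\,\delta c-\tfrac13[a,b][f,c]\in\Xi_0 .
\]
Applying this in either tensor factor, we see that $3T(a,b,f,c,c')$ is the class of each of
\[
[a,b][f,c]\oo[a',b']\,\delta c'
\qquad\text{and}\qquad
[a,b]\,\delta c\oo[a',b'][f,c'] .
\]
The first expression shows that $T$ changes sign when $f$ and $c$ are exchanged. The second shows the same for $f$ and $c'$. So $T$ is alternating in $f,c,c'$.

The first expression is also unchanged when the pairs $(a,b)$ and $(f,c)$ are exchanged. Hence $T$ is alternating in $a,b,c'$ as well, and therefore in all five arguments. In particular $T$ is invariant under cyclic permutations of $a,b,c$. Now \eqref{eq:cramer} gives $3T=0$.
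\end{proof}

\section{The Koszul homology of the quadrics}\label{sec:koszul}

Let $\mc{K}$ be the Koszul complex of $W$ on $S$, with $\mc{K}_i=\bw^iW\oo S(-2i)$. Its homology modules $H_i=H_i(\mc{K})$ are graded $B$-modules, and $H_0=B$. In this section we compute $H_i$ in all degrees $n\geq3i+2$.

Near a point of $X$, the sheaf $W\oo\mc{O}_{\PP V}$ has a basis in which some elements map to a regular sequence generating $\mc{I}$ and the others map to zero. The latter restrict to a basis of $\xi$. It follows that reducing cycles modulo $I$ identifies the sheaf associated with $H_i$ with $\bw^i\xi\oo L^{-2i}\subset\bw^iW\oo L^{-2i}$. We write
\[
\theta_{i,n}:(H_i)_n\lra H^0\left(X,\bw^i\xi\oo L^{n-2i}\right)\subset\bw^iW\oo B_{n-2i}
\]
for the resulting maps. They are compatible with exterior multiplication.

\begin{theorem}\label{thm:koszul}
Fix $i\geq1$. For $L\gg0$, the map $\theta_{i,n}$ is
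\begin{enumerate}
\item surjective for all $n\geq3i+1$, and also for $n=3i$ if $i\geq2$;
\item injective for all $n\geq3i+2$.
\end{enumerate}
\end{theorem}

\begin{proof}
(1) The module $H_1$ is generated by $Z$, so $Z\oo\mc{O}_X\to\xi\oo L$ is surjective. Hence the natural map $\bw^iZ\oo\mc{O}_X\to\bw^iW\oo L^i$ has image $\bw^i\xi\oo L^i$. By Lemma~\ref{lem:onto},
\[
\bw^iZ\oo B_r\lra H^0\left(X,\bw^i\xi\oo L^{i+r}\right)
\]
is surjective for all $r\geq1$. This map factors through $\theta_{i,3i+r}$.

Proposition~\ref{prop:products} shows that $\theta_{2,6}$ is surjective. For $i>2$, the natural map $\bw^{i-2}Z\oo\bw^2\xi\to\bw^iW\oo L^{i-2}$ has image $\bw^i\xi\oo L^{i-2}$. Lemma~\ref{lem:onto} with $r=2$ gives a surjection
\[
\bw^{i-2}Z\oo H^0\left(X,\bw^2\xi\oo L^2\right)\lra H^0\left(X,\bw^i\xi\oo L^i\right),
\]
so $\theta_{i,3i}$ is surjective as well.

\smallskip

(2) We argue by induction on $i$. At the same time we prove that for each fixed $l$ and $L\gg0$,
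\begin{equation}\label{eq:reg-H}
\Tor_l^S(H_i,\CC)_n=0\quad\text{for }n>3i+1+l .
\end{equation}
For $i=0$ this is \eqref{eq:green}. Let $i\geq1$, and consider the spectral sequence
\[
E^2_{l,j}=\Tor_l^S(H_j,\CC)\Longrightarrow H_{l+j}(\mc{K}\oo_S\CC)=\bw^{l+j}W .
\]
For $l\leq1$ no nonzero differential leaves $E_{l,i}$. The differentials arriving at $E_{l,i}$ come from $E_{l+s,\,i-s+1}$ with $2\leq s\leq i+1$. By induction these terms live in degrees at most
\[
3(i-s+1)+1+l+s\leq3i+l .
\]
The abutment lives in degree $2(i+l)\leq3i+l$. So the generators and the relations of $H_i$ over $S$ have degrees at most $e=3i+1$.

A graded module with generators and relations in degrees at most $e$ is presented by its components of degree at most $e$ and the multiplication maps between them. Since $I$ annihilates $H_i$, we get an exact sequence
\[
\bigoplus_{n<e}V\oo(H_i)_n\oo B(-n-1)
\overset{\psi}{\lra}
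\bigoplus_{n\leq e}(H_i)_n\oo B(-n)\lra H_i\lra0,
\]
where $\psi(v\oo h\oo b)=vh\oo b-h\oo vb$. The finitely many spaces $(H_i)_n$ that occur are natural of weight $n$, being homology groups of complexes of natural maps. Multiplication by $V$ between them is natural too. After sheafifying and twisting by $L^e$, the map $\psi$ therefore becomes a natural map
\[
\bigoplus_{n<e}V\oo(H_i)_n\oo L^{e-n-1}\lra\bigoplus_{n\leq e}(H_i)_n\oo L^{e-n}
\]
of weight $e$, with cokernel $\bw^i\xi\oo L^{e-2i}$. Its kernel and image are natural, so their twists by $L^r$ have no higher cohomology for any $r\geq1$. Taking global sections gives
\[
(H_i)_{e+r}=H^0\left(X,\bw^i\xi\oo L^{e+r-2i}\right)\quad\text{for all }r\geq1,
\]
which proves (2).

It remains to prove \eqref{eq:reg-H}, that is, the exactness of \eqref{eq:three-term} for $M=H_i$ and $n\geq3i+2$. In this range $\theta_{i,n}$ and $\theta_{i,n+1}$ are bijective and $\theta_{i,n-1}$ is surjective. We may therefore replace $H_i$ by its module of sections. Exactness now follows from Lemma~\ref{lem:kernel-bundle}, since $H^1(X,\bw^{l+1}\mc{M}\oo\bw^i\xi\oo L^{n-1-2i})=0$ by Lemma~\ref{lem:natural}.
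\end{proof}

\section{The filtration by powers of the ideal}\label{sec:filtration}

The associated graded ring of $I$ is the direct sum over $r\geq0$ of the graded $R$-modules
\[
G_r=\bigoplus_{u\geq0}(I^u/I^{u+1})_{2u+r}.
\]
Each $G_r$ is generated by its degree zero part $B_r$. By \eqref{eq:conormal} there is an $R$-linear map
\[
\gamma_r:G_r\lra N_r=\bigoplus_{u\geq0}H^0(X,\Sym^u\eta\oo L^r),
\]
which is the identity in degree zero. We use it to describe the beginning of the minimal resolution of $G_r$.

\begin{proposition}\label{prop:layers}
Fix $q\geq1$. For $L\gg0$, the map $\gamma_r$ is surjective for all $r\geq1$ and bijective for all $r\geq2$. Moreover, for all $r\geq2$ and $k\leq q$,
\[
\Tor_k^R(G_r,\CC)_u=
\begin{cases}
H^0(X,\bw^k\xi\oo L^r)&\text{if }u=k,\\
0&\text{otherwise}.
\end{cases}
\]
\end{proposition}

\begin{proof}
Let $r\geq1$. By Lemma~\ref{lem:uniform}, the sheaf $\Sym(\eta)\oo L^r$ has no higher cohomology. Under this hypothesis the Kempf--Weyman technique \cite[Theorem~5.1.2]{Wey}, applied to \eqref{eq:xi}, gives
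\[
\Tor_k^R(N_r,\CC)_u=H^{u-k}\left(X,\bw^u\xi\oo L^r\right).
\]
For $k\leq q$ the right side vanishes unless $u\leq q+m$. Applying Lemma~\ref{lem:natural} to the sheaves $\bw^u\xi$ with $u\leq q+m$, we see that it vanishes unless $u=k$.

In particular, $N_r$ is generated by $B_r$, so $\gamma_r$ is surjective. Also, the relations of $N_r$ are generated by $H^0(X,\xi\oo L^r)\subset W\oo B_r$.

Now let $r\geq2$. By Theorem~\ref{thm:koszul}(1) the map $\theta_{1,r+2}$ is surjective. So each of these relations is the reduction modulo $I$ of an element $\sum w_j\oo f_j\in W\oo S_r$ with $\sum w_jf_j=0$. Such a relation already holds in $G_r$. Hence $\gamma_r$ is an isomorphism, and the formula for $\Tor$ follows.
\end{proof}

\section{The proof of Theorems~\ref{thm:main} and~\ref{thm:higher}}\label{sec:proof}

We give $(I^d)_n\subset\Rees(I)$ the bidegree $(d,n)$. Then $W\subset R$ has bidegree $(1,2)$, and only bidegrees with $n\geq2d$ occur. Fix $p\geq1$. We take $L\gg0$ so that Proposition~\ref{prop:layers} holds with $q=p+1$, and Theorem~\ref{thm:koszul} holds for all $i\leq p+1$.

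\subsection{Comparison with Koszul homology}

The following description of the syzygies of $\Rees(I)$ does not depend on $d$ once $d\geq i+2$.

\begin{proposition}\label{prop:compare}
Let $1\leq i\leq p$ and $n\geq2d$. If $d=i+1$, then
\[
\Tor_i^R(\Rees(I),\CC)_{(d,n)}\cong\ker(\theta_{i,n}).
\]
If $d\geq i+2$, then there is an exact sequence
\[
0\lra\coker(\theta_{i+1,n})\lra\Tor_i^R(\Rees(I),\CC)_{(d,n)}\lra\ker(\theta_{i,n})\lra0 .
\]
\end{proposition}

\begin{proof}
Let $F^0$ be the degree $n$ part of $\mc{K}$. We filter it by the subcomplexes $F^u$ with terms
\[
F^u_k=\bw^kW\oo(I^{u-k})_{n-2k},
\]
where $I^a=S$ for $a\leq0$. If $d\geq i+1$, then in homological degrees at most $i+1$ the complex $F^d$ is the bidegree $(d,n)$ part of the Koszul complex of the $R$-module $\Rees(I)$. Thus
\[
H_i(F^d)=\Tor_i^R(\Rees(I),\CC)_{(d,n)} .
\]
In the same way, $F^u/F^{u+1}$ is the degree $u$ part of the Koszul complex of $G_{n-2u}$. For $u<d$ we have $n-2u\geq2$, so Proposition~\ref{prop:layers} applies to this quotient.

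Let $k<d$ and $k\leq p+1$. The quotients $F^u/F^{u+1}$ with $k<u<d$ have no homology in degrees $k$ and $k-1$. Therefore $H_k(F^0/F^d)=H_k(F^0/F^{k+1})$. The complex $F^0/F^{k+1}$ vanishes above homological degree $k$, and in degree $k$ it coincides with its subcomplex $F^k/F^{k+1}$. It follows that
\[
H_k(F^0/F^d)=H_k(F^k/F^{k+1})=H^0\left(X,\bw^k\xi\oo L^{n-2k}\right)\subset\bw^kW\oo B_{n-2k}.
\]
Under this identification the map $H_k(F^0)\to H_k(F^0/F^d)$ is reduction modulo $I$, which is $\theta_{k,n}$.

Both assertions now follow from the exact sequence
\[
H_{i+1}(F^0)\to H_{i+1}(F^0/F^d)\to H_i(F^d)\to H_i(F^0)\to H_i(F^0/F^d).
\]
For $d=i+1$ we use that $F^0/F^d$ is zero in homological degree $i+1$.
\end{proof}

\subsection{The defining equations}

We prove Theorem~\ref{thm:main}. The $R$-module $S\oo R$ is free, and $\mc{J}\subset S\oo R_+$. Hence
\[
\mc{J}/R_+\mc{J}=\Tor_1^R(\Rees(I),\CC).
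\]
By Theorem~\ref{thm:koszul}, the map $\theta_{1,n}$ is injective for $n\geq5$ and $\theta_{2,n}$ is surjective for $n\geq6$. We examine the bidegrees $(d,n)$ with Proposition~\ref{prop:compare}.

If $d\geq3$, then $n\geq6$, so $(\mc{J}/R_+\mc{J})_{(d,n)}=0$. If $d=2$, the same holds unless $n=4$, and $\mc{J}_{(2,4)}=\ker(\Sym^2W\to\Sym^4V)$. The part of $\mc{J}$ with $d=1$ is the module of syzygies of $I$, which is generated over $S$ by $Z$. So $Z$ and $\mc{J}_{(2,4)}$ generate $\mc{J}$. Reducing modulo $V$ gives the statement about $A$.\qed

\subsection{Higher syzygies}

We prove Theorem~\ref{thm:higher}. As an $R$-module, $A$ is the direct summand of $\Rees(I)$ formed by the bidegrees $(d,2d)$. Suppose that $1\leq i\leq p$ and $d>\frac{3i}{2}+1$. Then $d\geq i+2$, and $n=2d\geq3(i+1)$. By Theorem~\ref{thm:koszul}, $\theta_{i+1,n}$ is surjective and $\theta_{i,n}$ is injective. Proposition~\ref{prop:compare} gives $\Tor_i^R(A,\CC)_d=0$.\qed

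\section{Powers of the ideal and singularities of the Rees algebra}\label{sec:powers}

In this last section we prove Theorem~\ref{thm:powers}. We take $L\gg0$ so that Proposition~\ref{prop:layers} holds, and so that Lemma~\ref{lem:uniform} holds for $\mc{E}=\bw^l\mc{M}$ with $0\leq l\leq p+2$.

\begin{proof}[Proof of Theorem~\ref{thm:powers}]
(1) Let $f\in(I^{(d)})_n$ with $n\geq2d$, and suppose that $f\in I^u$ for some $u<d$. The class of $f$ in $G_{n-2u}$ is killed by $\gamma_{n-2u}$, which is injective because $n-2u\geq2$. Hence $f\in I^{u+1}$. By induction on $u$ we get $f\in I^d$.

Now let $n\geq2d-1$. The sheaf $(\mc{O}_{\PP V}/\mc{I}^d)(n)$ is filtered by the sheaves \eqref{eq:conormal} with $u<d$, and for these $n-2u\geq1$. They have no higher cohomology by Lemma~\ref{lem:uniform}. Their sections lift to $(I^u)_n$ because $\gamma_{n-2u}$ is surjective. Therefore $(\mc{O}_{\PP V}/\mc{I}^d)(n)$ has no higher cohomology, and $S_n$ surjects onto its sections. This gives $H^j(\PP V,\mc{I}^d(n))=0$ for $j\geq1$.

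\smallskip

(2) Filter $Q=S/I^{(d)}$ by the modules $I^{(u)}/I^{(d)}$. By the previous paragraph,
\[
(I^{(u)}/I^{(u+1)})_n=H^0(X,\Sym^u\eta\oo L^{n-2u})
\quad\text{for }u<d,\ n\geq2d-1 .
\]
Let $n\geq2d$ and $l\leq p+1$. For $u<d$ we have $n-1-2u\geq1$, so Lemma~\ref{lem:uniform} gives
\[
H^1\left(X,\bw^{l+1}\mc{M}\oo\Sym^u\eta\oo L^{n-1-2u}\right)=0 .
\]
By Lemma~\ref{lem:kernel-bundle}, the complex \eqref{eq:three-term} is exact for each layer of $Q$, and hence for $Q$. It follows that
\[
\Tor_l^S(I^{(d)},\CC)_{n+l}=\Tor_{l+1}^S(Q,\CC)_{n+l}=0
\quad\text{for }l\leq p,\ n\geq2d+1 .
\]
In this range \eqref{eq:three-term} only involves components of degree at least $2d$, where $I^d$ and $I^{(d)}$ agree. So the same vanishing holds for $I^d$. Since $I^d$ is generated in degree $2d$, this proves (2).

\smallskip

Finally, let $\widetilde{\PP}\subset\PP V\times\PP W$ be the graph of $\Phi$. It is the blowup of $\PP V$ along $X$, so it is smooth. Let $E$ be the exceptional divisor. The hyperplane classes of the two factors restrict to $H$ and $2H-E$. Because the center of the blowup is smooth,
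\[
H^j\left(\widetilde{\PP},\,rH+d(2H-E)\right)=H^j\left(\PP V,\mc{I}^d(2d+r)\right)
\quad\text{for }d,r\geq0 .
\]
By (1), this group is $(I^d)_{2d+r}$ for $j=0$ and vanishes for $j>0$.

Let $Y$ be the total space of $\mc{O}(-H)\oplus\mc{O}(E-2H)$ on $\widetilde{\PP}$. We have just shown that $H^0(Y,\mc{O}_Y)=\Rees(I)$ and $H^j(Y,\mc{O}_Y)=0$ for $j>0$. As $Y$ is a subbundle of $\widetilde{\PP}\times(V^{\vee}\oplus W^{\vee})$, the map $Y\to\Spec\Rees(I)$ is proper. It is an isomorphism over the points whose components in $V^{\vee}$ and $W^{\vee}$ are both nonzero. It is thus a resolution of singularities, and $\Rees(I)$ has rational singularities.

The ring $A$ is the ring of invariants of $\CC^*$ acting on $\Rees(I)$ through the grading by $r$. By Boutot's theorem \cite{Bou}, quotients by reductive groups preserve rational singularities, so $A$ has rational singularities too. Both rings are then normal and Cohen--Macaulay \cite[Theorem~5.10]{KM}.
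\end{proof}

The $t\times t$ minors of a generic matrix cut out a secant variety of the Segre variety. This suggests a counterpart of the problem of \cite{BCV} for larger $t$, which our argument does not reach because secant varieties are singular.

\begin{question}
Let $X$ be a smooth projective curve and fix $t\geq3$. For $L\gg0$, is the Rees algebra of the ideal of the variety of $(t-1)$-secant $(t-2)$-planes to $X$ defined by quadrics?
\end{question}

\end{document}
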